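\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{{\bf On the measure of maximal entropy of cohomologically hyperbolic maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A meromorphic self-map of a compact K\"ahler manifold whose largest dynamical degree $d$ occurs only once has at most one invariant probability measure of entropy $\log d$. No stability of the map and no integrability of the measure are required.
\end{abstract}

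Keywords: meromorphic maps, dynamical degrees, entropy.

Classification: 37F80, 32H50, 37A35.

\section*{Introduction}

Let $f$ be a dominant meromorphic self-map of a compact connected K\"ahler manifold $(X,\omega)$ of dimension $k$. It is \emph{cohomologically hyperbolic} if one of its dynamical degrees, $d=d_s$, is strictly larger than the others. Invariant measures have entropy at most $\log d$ (see \cite{DS1}), and we say that those of entropy $\log d$ have \emph{maximal entropy}. Part of a conjecture of V. Guedj \cite{G1} is that there cannot be two of them.

This is known for H\'enon maps (see \cite{BLS}), for endomorphisms of $\Pp^k$ and more generally for $s=k$ (see \cite{BD}, \cite{G2}, \cite{DS2}), and for automorphisms with simple action on cohomology (see \cite{DTD}). For regular automorphisms of $\Cc^k$ it is the theorem of H. de Th\'elin \cite{DT}.

The closest general result is due to M. Luo and Q. Zhou \cite{LZ}. They assume that $f$ has at most $d^n+o(d^n)$ isolated points of period $n$, and they check this for algebraically stable maps of surfaces and $s$-stable maps of $\Pp^k$. They obtain uniqueness among \emph{adapted} measures, those which integrate the logarithm of the distance to the indeterminacy and critical sets. We remove both restrictions.

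\begin{theorem}\label{main}
A cohomologically hyperbolic meromorphic self-map of a compact connected K\"ahler manifold has at most one measure of maximal entropy.

If such a measure exists, it gives no mass to proper analytic sets, its natural extension is a $K$-system, and it is the weak limit of
$$\frac1n\sum_{i=0}^{n-1}f^i_*\lambda_n,\qquad\text{where}\quad
\lambda_n=\frac{\omega^{k-s}\wedge (f^n)^*\omega^s}{\int\omega^{k-s}\wedge (f^n)^*\omega^s}.$$
\end{theorem}

The theorem does not address existence. It contains the result of \cite{DT}. It also shows that the measures of maximal entropy constructed in \cite{DDG} and \cite{DTV} are unique among all invariant measures, which \cite{LZ} proves among adapted ones.

Pesin theory does not apply to the measures we have to consider. We replace it by volume estimates in the manner of M. Gromov \cite{Gr}, using an idea familiar from J. Buzzi's work on piecewise smooth maps \cite{Bu}: the walls of a suitable partition carry less entropy than the map. This allows us to cut typical orbits into blocks and count them as intersections with diagonals. As in \cite{LZ}, uniqueness comes from a count whose constant is sharp. We obtain that constant by concentrating a K\"ahler form along the diagonal, an idea of J.-P. Demailly and M. P\u{a}un \cite{DP}, which we use in the optimal form due to D. Witt Nystr\"om \cite{WN}.

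\section{Background}

We first fix the notation and state the results we borrow. We then prove four lemmas.

\subsection{Meromorphic maps and spaces of orbits}

We normalize $\int\omega^k=1$ and $dd^c\log|\tau|=[\tau=0]$. Let $I$ be the indeterminacy set of $f$, and let $\Sigma$ be the union of $I$ and the critical set. An \emph{invariant measure} is a probability $\nu$ with $\nu(I)=0$ and $f_*\nu=\nu$. Pull-backs by $f^n$ are computed on a Zariski open set and extended by zero. We put
$$D_p(n)=\int\omega^{k-p}\wedge(f^n)^*\omega^p,\qquad d_p=\lim D_p(n)^{1/n},$$
and $D_{k+1}=0$. Throughout, $d=d_s>d_p$ for $p\neq s$. In particular $s\geq1$ and $d>1$.

Let $\Gamma_{[a,b]}\subset X^{b-a+1}$ be the closure of the set of segments $(x_a,\dots,x_b)$ with $x_i\notin\Sigma$ and $x_{i+1}=f(x_i)$. It is an irreducible analytic set of dimension $k$. Distances between segments are measured by $\max_i\dist(x_i,y_i)$. We write $\omega_i$ for the pull-back of $\omega$ by $x_i$, and $\Omega=\sum_{i=a}^b\omega_i$. A \emph{model} of $\Gamma_{[a,b]}$ is a compact K\"ahler manifold with a modification onto it. Outside proper analytic subsets, the first coordinate identifies all the models with $X$.

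Let $\Gamma\subset X^{\mathbb Z}$ be the compact set of sequences all of whose segments lie in the $\Gamma_{[a,b]}$, and let $\sigma$ be the shift. The natural extension of an invariant measure of $f$ is a $\sigma$-invariant measure on $\Gamma$ with the same entropy.

We write $\alpha\preceq\beta$ if the $(1,1)$-class of $\beta-\alpha$ is pseudoeffective. If $\alpha\preceq\beta$ are nef, replacing $\alpha$ by $\beta$ in an intersection number of nef classes cannot decrease it. On a model each $\omega_i$ is big, so every class is $\preceq$ a multiple of $\omega_i$.

We use the following four results.

\medskip
{\bf Pull-backs} (\cite{DS1}). For a positive closed $(p,p)$-current $S$, the mass of $(f^n)^*S$ is at most $CD_p(n)\|S\|$, where $C$ depends only on $(X,\omega)$. Hence $CD_s$ is submultiplicative and $D_s(n)\geq d^n/C$. By induction, for $0=i_0\leq i_1\leq\dots\leq i_k\leq n$,
\begin{equation}\label{DS}
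\int_{\Gamma_{[0,n]}}\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\leq C\prod_{j=1}^kD_{k-j+1}(i_j-i_{j-1}).
\end{equation}

{\bf Local entropy} (\cite{BK}). Let $\nu$ be ergodic on $\Gamma$ with entropy $\log d$, and let $d'<d$. If $\delta$ is small, then for almost every $x$ and all large $n$,
\begin{equation}\label{BK}
\nu\{x':\ \dist(x_i,x_i')\leq4\delta\text{ for }0\leq i\leq n\}\leq d'^{-n}.
\end{equation}
The same holds with $-n\leq i\leq0$.

\medskip
{\bf Reverse Khovanskii--Teissier inequality} (J. Xiao, D. Popovici; see \cite[\S5]{LX}). Nef classes $\kappa,\alpha,\beta$ on a compact K\"ahler manifold of dimension $2k$ satisfy
\begin{equation}\label{KT}
(\kappa^{2k})(\alpha^k\beta^k)\leq\binom{2k}{k}(\alpha^k\kappa^k)(\kappa^k\beta^k).
\end{equation}

{\bf Deformation to the normal bundle} (\cite[Theorem A]{WN}). Let $\Delta$ be a submanifold of a compact connected K\"ahler manifold $(Y,h)$. Its normal bundle $\cN$ is an open subset of the fibre over $0$ in the blow-up of $Y\times\Pp^1$ along $\Delta\times\{0\}$. For every $\eps>0$ there are a smooth modification $\cY$ of this blow-up, with centre in the complement of $\cN$ in that fibre, and a K\"ahler form $\Theta$ on $\cY$ equal to $h$ on the fibre over $1$, such that
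\begin{equation}\label{WN}
\int_{\cN}\Theta^{\dim Y}\geq(1-\eps)\int_Yh^{\dim Y}.
\end{equation}

\subsection{Some properties}

The first assertion below is a theorem of F. Hu \cite{Hu}. We include a short proof which, like his, rests on the Hodge index theorem.

\begin{lemma}\label{degrees}
There are $c>0$ and $0<\theta<1$ such that $D_s(n)\sim c\,d^n$ and
$$\int_{\Gamma_{[0,n]}}\Omega^k\leq Cd^n,\qquad
\int_{\Gamma_{[0,n]}}\omega_m\wedge\Omega^{k-1}\leq Cd^n\theta^{\min(m,n-m)}\quad(0\leq m\leq n).$$
\end{lemma}

\begin{proof}
Choose $\theta_0<1$ with $d_p<\theta_0d$ for $p\neq s$. If $s=k$, then $D_s(n)=d^n$. Otherwise put
$$E(a,b)=\int_{\Gamma_{[0,n+1]}}\omega_0^a\,\omega_1^{k-s-a}\,\omega_n^{s-b}\,\omega_{n+1}^b.$$
Each of $\omega_i,\omega_{i+1}$ is $\preceq$ a fixed multiple of the other, so these numbers are comparable to $D_s(n)$.

For $a<k-s$ and $b<s$, consider the intersection form defined by $\omega_0^a\omega_1^{k-s-1-a}\omega_n^{s-1-b}\omega_{n+1}^b$. Its Gram matrix on $\omega_0,\omega_1,\omega_n,\omega_{n+1}$ has at most one positive eigenvalue (see \cite{DN}). By (\ref{DS}), the two diagonal $2\times2$ blocks are $O((\theta_0d)^n)$. If they are replaced by zero, the eigenvalues become the singular values of the off-diagonal block and their opposites. The smaller singular value is therefore $O((\theta_0d)^n)$. Taking the determinant of that block gives
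$$\frac{E(a+1,b+1)E(a,b)}{E(a+1,b)E(a,b+1)}=1+O(\theta_0^n).$$
The product of these ratios is $D_s(n+1)D_s(n-1)/D_s(n)^2$. So the second differences of $\log D_s(n)$ decay exponentially, and $D_s(n)\sim c\,d^n$.

Now (\ref{DS}) is at most $Cd^n\theta_0^{\,i_{k-s}+n-i_{k-s+1}}$. With $\theta=\theta_0^{1/k}$, this is at most $Cd^n\prod_j\theta^{\min(i_j,n-i_j)}$. Summing over the indices gives the two estimates.
\end{proof}

By Lelong's theorem, an analytic set of pure dimension $p\leq k$ in $X^n$ has volume at least $c(\delta)>0$ in a ball of radius $\delta$ centred on it, with $c(\delta)$ independent of $n$. As in \cite{Gr}, it follows that $\sigma$ has topological entropy at most $\log d$.

We call a closed set $\Lambda\subset X$ \emph{thin} if, for every $\delta>0$, the $\delta$-separated subsets of $\{y\in\Gamma_{[-m,m]}:y_0\in\Lambda\}$ have $O(\theta^{m/4}d^{2m})$ elements. A finite union of thin sets is thin. A \emph{grid} is a finite family $\cP$ of disjoint open sets, the \emph{cells}, such that the complement of their union is thin and contains $\Sigma$. This complement is the \emph{wall} of $\cP$; it contains the boundaries of the cells. We write $\cP(a)$ for the cell containing $a$.

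\begin{lemma}\label{thin}
Proper analytic subsets of $X$ are thin. Every grid can be refined by a grid with arbitrarily small cells.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a proper analytic set. Take a K\"ahler modification $(\tilde X,\tilde\omega)$ of $X$ in which the preimage of $\Lambda$ is a divisor $E$. Lift $\Gamma_{[-m,m]}$ to $\tilde X\times X^{2m+1}$ through the coordinate $y_0$. The preimage of $E$ in this lift has pure dimension $k-1$ and projects onto $\{y_0\in\Lambda\}$. Since $E,\tilde\omega\preceq C\omega_0$, its volume for $\Omega+\tilde\omega$ is at most $C\int\omega_0\wedge\Omega^{k-1}\leq C\theta^md^{2m}$. Lelong's theorem shows that $\Lambda$ is thin.

Next let $K$ be a compact set in a chart, and let $l$ be the real or imaginary part of a coordinate. We show that $K\cap\{l=t\}$ is thin for almost every $t$. This is enough: we cover $X$ by finitely many small boxes with thin faces, add the faces to the wall, and subdivide each cell according to the boxes containing its points.

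Let $U$ be a neighbourhood of $K$, relatively compact in the chart. Let $A_m(t)$ be the $(2k-1)$-dimensional Hausdorff measure, for the product Riemannian metric, of
$$S_t=\{y\in\Gamma_{[-m,m]}:\ y_0\in U,\ l(y_0)=t\}.$$
The coarea formula and the Cauchy--Schwarz inequality give
$$\int A_m(t)\,dt\leq C\Big(\int\omega_0\wedge\Omega^{k-1}\Big)^{1/2}\Big(\int\Omega^k\Big)^{1/2}\leq C\theta^{m/2}d^{2m}.$$
Hence $A_m(t)=O(\theta^{m/3}d^{2m})$ for almost every $t$. It remains to prove that $S_t$ has measure at least $c(r)m^{1-k}$ in a ball of small radius $r$ centred at any of its points with $y_0\in K$.

We use a product of charts of bounded distortion centred at that point. Then $\Gamma_{[-m,m]}$ is analytic in a Euclidean ball $\{|y|<r\}$ of $\Cc^{k(2m+1)}$, and $l-t=\operatorname{Re}g$ with $g$ linear. Let $A$ be any linear map to $\Cc^{k-1}$, and let $0<r'<r$. We claim that $S_t\cap\ker A$ meets the sphere $|y|=r'$.

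Indeed, $Z=\Gamma_{[-m,m]}\cap\ker A\cap\{|y|<r'\}$ contains $0$ and has no isolated point. If the claim failed, $g|_Z$ would be proper over a narrow strip around the imaginary axis. Its image in the strip would be analytic and bounded, hence discrete. The fibre $Z\cap\{g=0\}$ would then be compact and open in $Z$. This is impossible, since a ball contains no compact analytic set of positive dimension.

Now take $A$ with independent standard Gaussian entries, and $r'$ uniform in $(r/2,r)$. With probability at least $1/2$ we have $\|A\|\leq C\sqrt m$. Cover $S_t\cap\{r/2<|y|<r\}$ by balls $B(p_j,r_j)$ centred on this set. When $\|A\|\leq C\sqrt m$, the claim gives an index $j$ with $|Ap_j|\leq C\sqrt m\,r_j$ and $\big||p_j|-r'\big|\leq r_j$. Adding the probabilities of these events, we get
$$\tfrac12\leq Cm^{k-1}\sum_j(r_j/r)^{2k-1},$$
which is the required lower bound.
\end{proof}

In the next two lemmas, $\nu$ is an ergodic measure on $\Gamma$ of entropy $\log d$. We fix $\delta$ such that (\ref{BK}) holds in both time directions with $d'=\theta^{1/16}d$. Let $B_m(\Lambda)$ be the set of $x\in\Gamma$ whose segment on $[-m,m]$ is at distance at most $\delta$ from some $y\in\Gamma_{[-m,m]}$ with $y_0\in\Lambda$. These sets decrease with $m$.

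\begin{lemma}\label{avoid}
Let $\Lambda$ be thin. For almost every $x$ and all large $m$, none of $\sigma^{-m}x$, $x$, $\sigma^mx$ lies in $B_m(\Lambda)$. In particular $\nu\{x_0\in\Lambda\}=0$.
\end{lemma}

\begin{proof}
The set $\sigma^{-m}B_m(\Lambda)$ is covered by $O(\theta^{m/4}d^{2m})$ sets of diameter at most $4\delta$ on $[0,2m]$. Let $G$ be the set where (\ref{BK}) holds for all $n\geq n_0$. For large $m$, each of these sets which meets $G$ has measure at most $\theta^{-m/8}d^{-2m}$. So $\nu(G\cap\sigma^{-m}B_m(\Lambda))=O(\theta^{m/8})$. We apply the Borel--Cantelli lemma and let $n_0\to\infty$. This treats $\sigma^mx$, and $\sigma^{-m}x$ is symmetric. By invariance $\nu(B_m(\Lambda))\to0$, which treats $x$.
\end{proof}

Thus almost every $x$ avoids $\Sigma$, and $Df$ identifies the tangent spaces at all the $x_i$. We may regard the $\omega_i$ as Hermitian forms on $T_{x_0}X$.

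\begin{lemma}\label{expansion}
For almost every $x$ and every $K>0$, we have $\sum_{|i|\leq n}\omega_i\geq K\omega_0$ at $x$ when $n$ is large.
\end{lemma}

\begin{proof}
Let $a_n(x)$ be the trace of $\omega_0$ with respect to $Q_n=\sum_{|i|\leq n}\omega_i$. It decreases with $n$. For $|i|\leq n$, the number $a_{2n}(\sigma^ix)$ is at most the trace of $\omega_i$ with respect to $Q_n$ at $x$. These traces add up to $k$. Hence $\int a_{2n}\,d\nu\leq k/(2n+1)$, and $a_n\to0$ almost everywhere.
\end{proof}

\section{Proof of the theorem}

Almost all ergodic components of a measure of maximal entropy have maximal entropy. So let $\nu$ be an ergodic measure of maximal entropy; we use the same letter for its natural extension. We will prove that for every smooth real function $\varphi$ on $X$ and every $\gamma>0$,
\begin{equation}\label{LLN}
\lambda_n\Big\{\Big|\frac1n\sum_{i=0}^{n-1}\varphi\circ f^i-\int\varphi\,d\nu\Big|\leq3\gamma\Big\}\longrightarrow1.
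\end{equation}
Since $\lambda_n$ does not depend on $\nu$, this gives uniqueness and the formula for $\nu$. Lemmas \ref{thin} and \ref{avoid} show that proper analytic sets have measure zero.

The $K$-property then follows by F. Ledrappier's argument \cite{Le}. The dynamical degrees of $f\times f$ are $\max_{p+p'=j}d_pd_{p'}$, so this map is cohomologically hyperbolic with largest degree $d^2$. The relatively independent self-joining of $\nu$ over its Pinsker factor has entropy $2\log d$. By uniqueness it equals $\nu\otimes\nu$, so the Pinsker factor is trivial.

To prove (\ref{LLN}) we may assume $\int\varphi\,d\nu=0$. Fix a grid $\cP$ whose cells have diameter less than $\delta$, and on whose cells $\varphi$ varies by less than $\gamma$. We also ask that the closure of each cell lie in a chart where $\omega$ has a potential. The letter $z$ denotes the chart chosen for the cell under consideration.

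Let $\cP'$ be a grid refining $\cP$, let $L>M$ be integers, and let $G\subset\Gamma$ be a set of orbits avoiding the wall of $\cP'$. Consider times $0=t_0<\dots<t_r=T$ with gaps at least $2L$. We call $x$ \emph{admissible} for these times if all the $\sigma^{t_j}x$ are in $G$ and $\cP'(x_i)=\cP'(x_{T+i})$ for $|i|\leq2L$. In that case put $P_i=\cP'(x_i)$ if $i$ is within $M$ of some $t_j$, and $P_i=\cP(x_i)$ otherwise. Define
$$W=\prod_{j=1}^r\{y^j\in\Gamma_{[t_{j-1},t_j]}:\ y^j_i\in P_i\text{ for all }i\}.$$
This is a complex manifold of dimension $rk$, because the cells avoid $\Sigma$. Its points are cyclic pseudo-orbits with jumps
$$F_j=z(y^{j+1}_{t_j})-z(y^j_{t_j})\quad(j<r),\qquad F_r=z(y^1_0)-z(y^r_T).$$
Let $\Bb(\rho)$ be the ball of radius $\rho$ about $0$ in $\Cc^k$. The first of our two propositions takes the place of Pesin theory.

\begin{proposition}\label{proper}
Given $\eps,\eta>0$ and an integer $N_1$, we can choose $L>M\geq N_1$, a grid $\cP'$ with cells of diameter less than $\eta$, a set $G$ with $\nu(G)>1-\eps$, and $\rho>0$, with the following property. For all times as above and every admissible $x$, the map $(F_1,\dots,F_r):W\to\Cc^{rk}$ is proper over $\Bb(\rho)^r$.
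\end{proposition}

The fibres over $\Bb(\rho)^r$ are compact analytic sets in a product of charts, so they are finite. We denote by $\deg W$ the degree of this branched covering.

The second proposition will bound these degrees with a sharp constant. From now on $C$ denotes constants independent of $\eps$ and of all later choices. If $\alpha$ is a form on a model of $\Gamma_{[-N_1,N_1]}$, we write $\alpha_m$ for its translate to the window centred at time $m$. Together with a form $\beta$ on the window $[0,N_1]$, it can be pulled back to a model of $\Gamma_{[0,m+N_1]}$.

\begin{proposition}\label{kernel}
Let $\eps>0$ be small and put $b=\binom ks c\,\eps^k$. There are an integer $N_1$, models $Y^-$ of $\Gamma_{[-N_1,N_1]}$ and $Y^+$ of $\Gamma_{[0,N_1]}$, smooth closed semipositive $(1,1)$-forms $\alpha$ on $Y^-$ and $\beta$ on $Y^+$, a number $\eta>0$ and a set $G'$ with $\nu(G')>1-\eps$, such that:

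(a) For large $m$, the measure $\alpha_m^s\wedge\beta^{k-s}-\eps^k\omega_0^{k-s}\wedge\omega_m^s$ is positive, of mass at most $\eps^{k+1}d^m$.

(b) For every $\rho>0$ there are $A\geq1$ and a smooth function $\psi$ on $Y^-\times Y^+$ such that $\vartheta=\alpha+\beta+dd^c\psi$ satisfies $0\leq\vartheta\leq A(\alpha+\beta)$ and has the following property. For each $x\in G'$ there is a semipositive $(1,1)$-form $\kappa_x$ on $\Cc^k$, with bounded coefficients vanishing outside $\Bb(\rho)$, such that
$$\int\kappa_x^k\geq(1-C\eps)b,\qquad\vartheta\geq F^*\kappa_x,\quad\text{where }F(y,y')=z(y_0')-z(y_0).$$
The last inequality holds at almost every $(y,y')$ with $\dist(y_0',x_0)<\eta$ and $\dist(y_i,x_i)<\eta$ for $-N_1\leq i\leq0$.
\end{proposition}

We first deduce (\ref{LLN}) from the two propositions, and prove them afterwards.

\subsection{End of the proof of the theorem}

Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[-2\gamma,2\gamma]$ and to $0$ outside $[-3\gamma,3\gamma]$. Put $g_n(y)=\chi(\frac1n\sum_{i<n}\varphi(y_i))$. If (\ref{LLN}) fails, there is $q\in[1/2,1)$ such that
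\begin{equation}\label{absurd}
\int g_n\,d\lambda_n\leq q
\end{equation}
for infinitely many $n$. We will deduce that $\nu$ has entropy less than $\log d$.

We make our choices in the following order. We take $\eps$ small in terms of $q$. Proposition \ref{kernel} gives $N_1,\alpha,\beta,\eta,G'$. Proposition \ref{proper} gives $M,L,\cP',G,\rho$. Part (b) then gives $\vartheta$ and $A$. We fix $r_0$ with $(2A^k)^{1/r_0}\leq1+\eps$. Finally we take a large $n\geq2L$ satisfying (\ref{absurd}). Constants $C'$ may depend on the choices made before $n$. By the ergodic theorem, the set
$$G_n=G\cap G'\cap\Big\{\Big|\frac1n\sum_{i<n}\varphi(x_i)\Big|\leq\gamma\Big\}$$
has measure greater than $1-3\eps$.

Fix for the moment times $0=t_0<\dots<t_r=T$ which are multiples of $n$, and put $m_j=t_j-t_{j-1}$. Call the $j$-th block \emph{short} if $m_j=n$, and let $e$ be the number of short blocks.

\medskip
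{\bf An integral over cyclic pseudo-orbits}

Let $Z_j$ be a model of $\Gamma_{[0,m_j+N_1]}$ which maps holomorphically to $Y^+$ by its initial window and to $Y^-$ by its final one. It carries the forms $\alpha^{(j)}=\alpha_{m_j}$, $\beta^{(j)}=\beta$ and $\Omega^{(j)}=\omega_0+\dots+\omega_{m_j}$. Put $(g^{(j)},q_j)=(g_n,q)$ for a short block and $(g^{(j)},q_j)=(1,1)$ otherwise. Let $\vartheta_j$ be the form $\vartheta$ taken on the final window of $Z_j$ and the initial window of $Z_{j+1}$, with indices modulo $r$. We claim that
\begin{equation}\label{chain}
J:=\int_{Z_1\times\dots\times Z_r}\prod_jg^{(j)}\bigwedge_j\vartheta_j^k\ \leq\ 2A^k(1+C\eps)^r\,b^r\,q^e\,d^T.
\end{equation}

Suppose first that $r\leq r_0$. Let $J'$ be the same integral with $\vartheta_r$ replaced by $\alpha^{(r)}+\beta^{(1)}$. Let $J''$ be the integral with every $\vartheta_j$ replaced by $\alpha^{(j)}+\beta^{(j+1)}$. Since each $Z_j$ has dimension $k$,
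$$J''=\sum_{p=0}^k\prod_{j=1}^r\binom kp\int_{Z_j}g^{(j)}\,\alpha_{m_j}^p\wedge\beta^{k-p}.$$
For $p\neq s$, the $j$-th factor is at most $C'D_p(m_j)=o(d^{m_j})$. For $p=s$, it is at most $(1+C\eps)b\,q_jd^{m_j}$, by (a), (\ref{absurd}) and Lemma \ref{degrees}.

Put $g=\prod g^{(j)}$ and $\Xi=\sum_j(\Omega^{(j)}+\alpha^{(j)}+\beta^{(j)})$. For the average $S=\frac1n\sum_{i<n}\varphi(y_i)$, both $\pm dd^cS$ and $dS\wedge d^cS$ are at most $C\Omega/n$, the latter by Cauchy--Schwarz. So $\pm dd^cg\leq C'\Xi/n$. The difference $J'-J''$ is a sum of at most $kr_0$ terms $\int g\,dd^c\psi\wedge R$, where $R$ is a product of closed forms lying between $0$ and $A\Xi$. Stokes' formula and Lemma \ref{degrees} give
$$|J'-J''|\leq\frac{C'}n\int\Xi^{rk}\leq\frac{C'}n\,d^T.$$
Thus for large $n$, uniformly in $r\leq r_0$ and $m_j\geq n$,
\begin{equation}\label{group}
J'\leq2\prod_j(1+C\eps)b\,q_jd^{m_j}.
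\end{equation}

For general $r$, divide the blocks into $\lceil r/r_0\rceil$ consecutive groups of at most $r_0$ blocks. At the end of each group, bound $\vartheta_j$ by $A(\alpha^{(j)}+\beta^{(j+1)})$ and expand the $k$-th power. For dimension reasons, the exponent $p$ of $\alpha$ is the same at all these places in a nonzero term. Allowing $p$ to vary from group to group only adds nonnegative terms. So $J$ is at most $A^{k\lceil r/r_0\rceil}$ times the product of the integrals $J'$ of the groups. Now (\ref{group}) and the choice of $r_0$ give (\ref{chain}).

\medskip
{\bf From the integral to separated sets}

Consider the admissible $x$ with all the $\sigma^{t_j}x$ in $G_n$. The corresponding sets $W$ are equal or disjoint, and $\prod g^{(j)}=1$ on them. Since $M\geq N_1$ and the cells of $\cP'$ have diameter less than $\eta$, we can apply (b) at each jump; for $F_r$ we use the point $x$ itself. So $W$ contributes at least $((1-C\eps)b)^r\deg W$ to $J$. The factor $b^r$ cancels, and
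\begin{equation}\label{sumdeg}
\sum_W\deg W\leq C'(1+C\eps)^rq^ed^T.
\end{equation}

Let $V\subset W$ be defined by $F_1=\dots=F_{r-1}=0$ and $|F_r|<\rho$. It is an open subset of the smooth part of $\Gamma_{[0,T]}$. The map $F_r:V\to\Bb(\rho)$ is proper, and its fibres have at most $\deg W$ points. On $V$ we have $\Omega=dd^cu$ with $|u|\leq CT$. We integrate by parts $k$ times against cut-off functions of $F_r$, as in the Chern--Levine--Nirenberg inequality, and obtain
$$\int_{V\cap\{|F_r|<\rho/2\}}\Omega^k\leq C'T^k\int_V(dd^c|F_r|^2)^k\leq C'T^k\deg W.$$

If moreover $|z(x_0)-z(x_T)|<\rho/4$, the segment of $x$ on $[0,T]$ is a point of $V$. In a ball of fixed small radius around it, $V$ is contained in $\{|F_r|<\rho/2\}$, and is therefore closed by properness. So Lelong's theorem applies. By (\ref{sumdeg}), a family of such $x$ which is $\delta'$-separated on $[0,T]$ has at most
\begin{equation}\label{count}
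C'(\delta')\,T^k(1+C\eps)^rq^ed^T
\end{equation}
elements. This holds for every $\delta'>0$.

\medskip
{\bf Conclusion}

Apply the ergodic theorem to $\sigma^n$. The set of points whose frequency of visits to $G_n$ exceeds $1-3\eps$ has positive measure. It is invariant under $\sigma^n$, so it meets $G_n$ in positive measure. We can therefore find $G_0\subset G_n$ of positive measure and $\ell_0$ such that:

- for $x\in G_0$ and $\ell\geq\ell_0$, at most $3\eps\ell$ of the points $\sigma^{jn}x$, $0\leq j<\ell$, are outside $G_n$;

- the cells $\cP'(x_i)$, $|i|\leq2L$, are the same for all $x\in G_0$, and $z(x_0)$ varies by less than $\rho/4$ on $G_0$.

By Khintchine's recurrence theorem, $G_0\cap\sigma^{-T}G_0$ has measure at least $\nu(G_0)^2/2$ for infinitely many $T=\ell n$. For $x$ in this set, take as times $t_j$ all the multiples of $n$ in $[0,T]$ at which the orbit is in $G_n$. Then $x$ is admissible, $r\leq\ell$ and $e\geq(1-6\eps)\ell$. There are at most $\exp(H(3\eps)\ell)$ possible sets of times, where $H(t)=-t\log t-(1-t)\log(1-t)$. We chose $\eps$ small, so we may assume
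$$\exp(H(3\eps))\,(1+C\eps)\,q^{1-6\eps}\leq q^{1/2}.$$
By (\ref{count}), the $\delta'$-separated subsets of $G_0\cap\sigma^{-T}G_0$ have at most $C'(\delta')T^k(q^{1/(2n)}d)^T$ elements.

On the other hand, apply (\ref{BK}) with $d'=q^{1/(4n)}d$. For small $\delta'$ and large $T$, a maximal $\delta'$-separated subset has at least $\nu(G_0)^2d'^{\,T}/4$ elements. This contradiction proves (\ref{LLN}), and with it the theorem.

\subsection{Proof of Proposition \ref{proper}}

Let $\Lambda$ and $\Lambda'$ denote the walls of $\cP$ and $\cP'$. By Lemma \ref{avoid} we can choose $M$, then $\cP'$, then $L$, so that the following conditions hold on a set $G$ of measure greater than $1-\eps$, made of orbits avoiding $\Lambda'$:

(i) $\sigma^{\pm m}x\notin B_m(\Lambda)$ for $m\geq M$;

(ii) the closure of $\cP'(x_i)$ is disjoint from $\Sigma$ for $|i|\leq M$;

(iii) $\sigma^ix\notin B_{L-M}(\Lambda')$ for $|i|\leq M$.

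Let $\overline W$ be the compact set defined like $W$ with the closures of the cells. It suffices to show that a point of $\overline W$ whose jumps are at most $\rho$ belongs to $W$.

Consider first a time $i$ at distance $m>M$ from the nearest $t_j$. The window $[i-m,i+m]$ lies in a single block, which stays $\delta$-close to $x$. By (i), the coordinate at time $i$ is not in $\Lambda$. So it lies in the open cell $P_i$.

Suppose now that no $\rho$ works for the times within $M$ of a jump. There are only finitely many itineraries on $[-2L,2L]$, and those around $0$ and $T$ agree. Letting the jump tend to zero, we obtain $x\in G$ and segments $y^-\in\Gamma_{[-2L,0]}$, $y^+\in\Gamma_{[0,2L]}$ with $y_0^-=y_0^+$. Their concatenation $y$ has $y_i\in\overline{\cP(x_i)}$ for $|i|\leq2L$ and $y_i\in\overline{\cP'(x_i)}$ for $|i|\leq M$. Moreover $y_i\in\Lambda'$ for some $|i|\leq M$.

For $M<|i|\leq L$, the previous argument gives $y_i\notin\Lambda$. Together with (ii), this shows that $y$ avoids $\Sigma$ on $[-L,L]$. So it is a true orbit there and belongs to $\Gamma_{[-L,L]}$. Since it is $\delta$-close to $x$, this contradicts (iii). \qed

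\subsection{Proof of Proposition \ref{kernel}}

We take $N$ large and $0<\eps'\leq\eps$ small, both in terms of $\eps$. Choose models $X^+$ of $\Gamma_{[0,N]}$ and $X^-$ of $\Gamma_{[-N,N]}$ for which the restriction map $\pi:X^-\to X^+$ is holomorphic. Choose K\"ahler forms $\omega^\pm\preceq\omega_0$ on them, and put
$$\alpha^0=\eps\omega_0+\omega_{-N}+\eps'\omega^-,\qquad\beta^0=\eps\omega_0+\omega_N+\eps'\omega^+.$$
The integer $N_1\geq N$ will be fixed at the end. On models $Y^\pm$ dominating $X^\pm$ we set
$$\alpha=\alpha^0+\eps'\sum_{i=0}^{N_1}\omega_{-i},\qquad\beta=\beta^0+\eps'\sum_{i=0}^{N_1}\omega_i.$$
The measure in (a) is positive. For $m\geq2N_1$, Lemma \ref{degrees} bounds its mass by
$$C\int_{\Gamma_{[0,m]}}(\omega_N+\omega_{m-N}+\eps'\Omega)\wedge\Omega^{k-1}\leq C(\theta^N+\eps')d^m.$$
So (a) holds, whatever the value of $N_1$.

We apply (\ref{WN}) to $Y=X^-\times X^+$, to $h=\alpha^0+\beta^0$ and to the graph $\Delta$ of $\pi$. Primes will indicate the second factor of $Y$, and $\tau$ is the coordinate on $\Pp^1$. For $\tau\neq0$, the restriction $\Theta_\tau$ of $\Theta$ to the fibre is a K\"ahler form on $Y$ cohomologous to $h$.

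Over a general point $y\in X^-$, the fibre $\cN_y$ is identified with $T_{y_0}X$. Near this fibre, $\cY$ has coordinates
$$w=z(y_0),\qquad u=\frac{z(y_0')-z(y_0)}\tau,\qquad\tau.$$
Let $\widehat\cN$ be a compact K\"ahler manifold which is a modification both of the closure of $\cN$ in $\cY$ and of $X^-\times_X\Pp(TX\oplus\Cc)$. Let $\kappa$ be the pull-back of $\Theta$ to $\widehat\cN$. The volume $v=\int_{\cN_y}\kappa^k$ is the same for all $y$ outside a proper analytic set. The main point is to prove
\begin{equation}\label{fibre}
v\geq(1-C\eps)b.
\end{equation}

\medskip
{\bf Bound for a Lelong number}

Over $Y\times\Cc$, the direct image of $\Theta$ is $h+dd^c\Psi$, with $\Psi$ quasi-psh. We may assume $\Psi\leq0$ for $|\tau|\leq1$. Let $t$ be the generic Lelong number of $\Psi$ along $\Delta\times\{0\}$. Then $\Psi-t\log|\tau|$ is smooth near $\cN$ in $\cY$. Its restriction $\Phi$ to $\cN$ satisfies $dd^c\Phi=\kappa-\alpha^0-\pi^*\beta^0$.

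The modification $\cY\to Y\times\Pp^1$ is an isomorphism over a general point of $Y\times\{0\}$. So $\Psi(\cdot,0)$ is an $h$-psh function, with Lelong number at least $t$ along $\Delta$. Let $\zeta$ be a fixed K\"ahler form on the blow-up of $X\times X$ along the diagonal. Take a K\"ahler modification of $Y$ which dominates the blow-up along $\Delta$, and on which $(y_0,y_0')$ lifts holomorphically to the blow-up of $X\times X$. Let $E$ be the strict transform of the exceptional divisor over $\Delta$. Then $tE\preceq h$ and $\zeta\preceq C(\omega_0+\omega_0')$.

We intersect $tE\preceq h$ with $\zeta^{k-1}\wedge\omega_{-N}^{k-s}\wedge(\omega_N')^s$. The integral of $\zeta^{k-1}$ on a general fibre of $E\to\Delta$ is a fixed positive number. We get
$$t\,D_s(2N)\leq C\,D_s(N)\big(\eps D_s(N)+D_{s-1}(N)+D_{s+1}(N)\big).$$
For large $N$, this gives $t\leq C\eps$.

\medskip
{\bf Bound for the class of $\kappa$}

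For a large constant $C_0$, the form $\xi=C_0\omega+\frac12dd^c\log(1+|u|^2)$ on $TX$ extends to a K\"ahler form on $\Pp(TX\oplus\Cc)$, with fibres of volume $1$. We claim that on $\widehat\cN$,
\begin{equation}\label{class}
\kappa\preceq\omega_{-N}+\omega_N+C\eps(\Omega+\xi),\qquad\Omega=\sum_{|i|\leq N}\omega_i.
\end{equation}

The norm of $Df$ is bounded by a constant times a negative power of $\dist(\cdot,I)$ (see \cite{DD}). So there is a quasi-psh function $\varrho\leq0$ on $X$, with logarithmic poles along $I$ and smooth elsewhere, such that $f$ is holomorphic with $\|Df\|\leq e^{-\varrho(a)}$ on each ball $B(a,e^{\varrho(a)})$. If $I$ is empty we take $\varrho$ constant. Choose also a quasi-psh function $\varrho^+\leq0$ on $X^+$ with $\omega_0+dd^c\varrho^+\geq\omega^+$.

For general $y\in X^-$ and $u\in T_{y_0}X$, put
$$r(y,u)=c_1(1+|u|^2)^{-1/2}\exp\sum_{i=0}^{N-1}\varrho(y_i),$$
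where $c_1>0$ is small and depends only on $X$. In a chart of a fixed finite atlas, consider the disc $\tau\mapsto y_0+\tau u$, $|\tau|\leq r(y,u)$. By induction on $i\leq N$, the map $f^i$ is holomorphic on this disc and sends it into the ball about $y_i$ of radius $Cc_1\exp\sum_{j=i}^{N-1}\varrho(y_j)$. Since $X^+\to X$ is a modification, the disc lifts to a disc $y'(\tau)$ in $X^+$. On it, the form $(\eps+\eps')\omega_0+\omega_N$ has a potential bounded independently of $(y,u)$. The sum of this potential and
$$\Psi(y,y'(\tau),\tau)-t\log|\tau|+\eps'\varrho^+(y'(\tau))$$
is subharmonic, including at $\tau=0$. By the maximum principle, the function
$$U=\Phi+\eps'\varrho^+\circ\pi+t\log r$$
is bounded above on a dense Zariski open subset of $\widehat\cN$. There it satisfies
$$dd^cU\geq\kappa-\alpha^0-(\eps+\eps')\omega_0-\omega_N-Ct\,\Omega-t\xi.$$
The right side is smooth on $\widehat\cN$. So $U$ extends to a quasi-psh function satisfying the same inequality everywhere. Since $t\leq C\eps$, this proves (\ref{class}).

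\medskip
{\bf The volume of a fibre}

Integration of $\xi^{k+j}$ along the fibres of $\Pp(TX\oplus\Cc)$ gives a form bounded by $C^j\omega^j$. Hence (\ref{class}) and Lemma \ref{degrees} give, for large $N$,
$$(\kappa^k\xi^k)\leq\int_{X^-}(\omega_{-N}+\omega_N+C\eps\Omega)^k\leq(1+C\eps)\binom ksc\,d^{2N}.$$
Keeping one term in each of $(\alpha^0)^k$ and $(\beta^0)^k$, we deduce from (\ref{WN}) that
$$(\kappa^{2k})\geq(1-\eps)\binom{2k}k\binom ks^2\eps^kD_s(N)^2.$$
By Fubini's theorem, $(\omega_0^k\kappa^k)=v\,(\omega_0^k\xi^k)$. So (\ref{KT}), applied to $\kappa,\omega_0,\xi$, reads
$$(\kappa^{2k})\leq\binom{2k}k\,v\,(\kappa^k\xi^k).$$
Since $D_s(N)\sim c\,d^N$, these three inequalities give (\ref{fibre}).

\medskip
{\bf The pointwise inequality}

We take $\vartheta=\Theta_\tau+Q$ with $\tau\neq0$ small, where $Q=\eps'\sum_{i=0}^{N_1}(\omega_{-i}+\omega_i')$. This form is cohomologous to $\alpha+\beta$. Since $h$ is K\"ahler on $Y$, we have $0\leq\vartheta\leq A(\alpha+\beta)$ for some $A$ depending on $\tau$.

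By Lemmas \ref{thin} and \ref{avoid}, the segment on $[-N,N]$ of almost every $x$ is a general point of $X^-$ in the above sense. Fix such an $x$, satisfying also Lemma \ref{expansion}, and put $w_0=z(x_0)$. Let $\varpi$ be the restriction of $\Theta$ to the corresponding fibre of $\cN$. It is a K\"ahler form in the variable $u\in\Cc^k$. Choose $R$ with $\int_{|u|<R}\varpi^k\geq(1-\eps)v$.

On the compact set $\{w=w_0,\ |u|\leq R\}$ of $\cN$, the form $\Theta|_{\cN}-(1-\eps)\varpi$ is positive definite on $\ker dw$. It becomes positive definite after adding $K\,dd^c|w|^2$ with $K$ large. By continuity,
$$\Theta_\tau+K\,dd^c|w|^2\geq(1-\eps)\varpi$$
for $|u|\leq R$ and $(w,\tau)$ near $(w_0,0)$.

Now use the coordinates $(w,F)$ on $Y$, where $F=\tau u$. By Lemma \ref{expansion}, if $N_1$ is large in terms of $x$, then $Q>K\,dd^c|w|^2$ on $\ker dF$ at the point $(w_0,0)$. So for some $K'$ we have
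$$Q+K'dd^c|F|^2\geq K\,dd^c|w|^2$$
near this point, and this persists when $N_1$ increases. For small $\tau$ and $|u|\leq R$, we have $K'dd^c|F|^2=K'|\tau|^2dd^c|u|^2\leq\eps\varpi$. Adding these inequalities gives
$$\vartheta\geq(1-2\eps)\varpi\quad\text{for }|F|\leq R|\tau|,$$
for all small $\tau$, and for $w$ in a neighbourhood of $w_0$ which does not depend on $\tau$.

Let $\kappa_x$ be the image under $u\mapsto\tau u$ of the form $(1-2\eps)\varpi$ on $\{|u|<R\}$, extended by zero. By (\ref{fibre}), it satisfies the requirements of (b) for some $\eta>0$ and all small $\tau$. After halving $\eta$, the same form serves for all points in a neighbourhood of $x$ in $\Gamma$. Finitely many of these neighbourhoods cover a set $G'$ of measure greater than $1-\eps$. We take the largest of the corresponding $N_1$ and the smallest $\eta$. Given $\rho$, we then take $\tau$ small enough for all of them, with $R|\tau|<\rho$. This proves the proposition and completes the proof of Theorem \ref{main}. \qed

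\end{document}
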